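\documentclass[reqno,12pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Quantum Simulation of Interacting Bosons with Gate Count Nearly Linear in the Spacetime Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic goal of unbounded Hamiltonian simulation is a cost that does not scale with the operator norm. For the Schr\"odinger equation with a smooth bounded potential this is achieved in the interaction picture, where quantum Magnus algorithms even superconverge. For interacting bosons, however, both parts of the Hamiltonian are unbounded. The best known gate counts for the $d$-dimensional Bose--Hubbard model on $N$ sites at constant filling are $\tO(N^2T)$ for general states and $\tO(NT^{d+1})$ for states of bounded initial density. We prove that for $d\le3$ the evolution of $\eta$ bosons for time $T$ can be implemented to operator-norm error $\eps$ with $NT(1+\eta/N)^{2/3}\polylog(N\eta T/\eps)$ two-qubit gates. No assumption is made on the state, and no quantum random access is used. At constant filling, and for coefficients that are piecewise constant in time, this is optimal up to logarithmic factors. The algorithm is a coherent form of adaptive time stepping, in which every adaptive decision depends only on exactly conserved quantities and can therefore be erased. It rests on a state-independent commutator estimate, which comes from the cancellation that also underlies superconvergence.
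\end{abstract}

\tableofcontents

\section{Introduction}

The task of Hamiltonian simulation is to build a quantum circuit that approximates the propagator
\[
\mathcal U(T,0)=\mathcal T\exp\Big(-i\int_0^T H(s)\,ds\Big).
\]
For a lattice of $N$ qubits with bounded local interactions, its gate complexity is essentially known. Haah, Hastings, Kothari and Low (HHKL)~\cite{HHKL} showed that $NT\polylog(NT/\eps)$ gates suffice for accuracy $\eps$, and that $\widetilde\Omega(NT)$ gates can be necessary. The cost is thus the spacetime volume of the simulated process.

Unbounded Hamiltonians are much less well understood, because the cost of general-purpose algorithms grows with the norm of the truncated or discretized operator. If $H$ is the sum of a fast-forwardable part and a bounded part, the interaction picture~\cite{LW} reduces this growth to a logarithm. For $-\frac12\Delta+V(x)$ with smooth $V$, quantum Magnus algorithms in the interaction picture also converge faster than their nominal order~\cite{AFL,FLS}. Borns-Weil, Fang and Zhang~\cite{BFZ} proved that this superconvergence holds uniformly in the size of a finite difference grid. The cause is a cancellation: each layer of a nested commutator gains a factor of the time step. They asked whether similar behavior occurs in other systems, and in particular for bosons.

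The standard model of interacting lattice bosons is the Bose--Hubbard Hamiltonian, which we take in the general form
\begin{equation}\label{eq:H}
H=\sum_{x,y}J_{xy}\,b_x^\dagger b_y+\sum_{x,y}U_{xy}\,n_xn_y,\qquad n_x=b_x^\dagger b_x,
\end{equation}
with bounded coefficients of finite range. Both sums are unbounded. In a system of $\eta$ bosons, all of them may gather on one bond, whose hopping term then has size $\eta$.

Two kinds of gate count are known for \eqref{eq:H}. For arbitrary states, the interaction picture needs $\tO(\eta T)$ queries of $\tO(N)$ gates each, where $\tO$ hides logarithmic factors. Query-optimal methods~\cite{CGWZ} affect only the logarithms, and the HHKL algorithm with local cutoff $\eta$ has the same cost. For initial states of low density, one can instead truncate the occupation numbers, as is done for other bosonic models in~\cite{Tong}. Bosons can reach a site from distance $\tO(T)$, so the cutoff is $\tO(T^d)$. In this way Kuwahara, Vu and Saito~\cite{KVS} obtained $\tO(NT^{d+1})$ gates, and they posed the optimal gate complexity as an open problem. Linear or almost linear light cones are known for special states and in one dimension~\cite{KS,YL}. See~\cite{LR,EL} for recent work on bounded-density states and~\cite{LM} for dissipative dynamics.

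\bigskip
\noindent\textbf{Challenges and Contributions:}

These bounds leave a basic question open.
\begin{center}
\textit{Can interacting bosons be simulated at the cost of their spacetime volume,\\ as spins can?}
\end{center}
We show that for \eqref{eq:H} the answer is yes in dimensions $d\le3$, for every input state. Theorem~\ref{thm:main} gives a circuit with
\[
NT\,(1+\eta/N)^{2/3}\,\polylog(N\eta T/\eps)
\]
gates, and Proposition~\ref{prop:lower} gives a matching lower bound at constant filling. For $\eta=\Theta(N)$ the comparison is as follows.
\begin{center}
\begin{tabular}{lll}
\hline
Method & Input states & Gates, up to logarithms\\
\hline
Interaction picture~\cite{LW} & all & $N^2T$\\
HHKL~\cite{HHKL} with cutoff $\eta$ & all & $N^2T$\\
Kuwahara--Vu--Saito~\cite{KVS} & low density & $NT^{d+1}$\\
Theorem~\ref{thm:main} ($d\le 3$) & all & $NT$\\
\hline
\end{tabular}
\end{center}

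Crowded regions need short time steps, but there are few of them. A classical solver would refine its time step only there~\cite{BO}. A quantum circuit faces three difficulties in doing the same.

The first is that the crowded regions are in superposition and move. A record of their location destroys interference unless it is erased, and after the evolution it can in general no longer be recomputed. We arrange the algorithm as a recursion on isolated blocks, using the HHKL decomposition, and let each decision depend on the state only through the boson numbers of these blocks. Those numbers are exactly conserved. The circuit itself is fixed: sorting networks move the crowded blocks into small registers, in the spirit of oblivious simulation~\cite{PF,Beals}.

The second difficulty is that we must then decide whether a block can be cut from its total boson number alone. Theorem~\ref{thm:LR} shows that $m$ bosons, however they are arranged, cannot carry information across a distance $w$ in time $t\le1$ unless $mt^2\gtrsim w^3$, up to logarithms. The exponent $3$ is what allows $d\le3$. It comes from a cancellation of the superconvergence type; a bound through the norms of the local terms would give only $mt\gtrsim w^2$.

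The third difficulty is that the blocks of the decomposition overlap, so a crowded site may be simulated many times. We pay for this by simulating a small block with $m$ bosons at cost $m^{2/3}$ per unit time, although its hopping term has norm of order $m$ (Theorem~\ref{thm:small}).

Our result concerns two-body density interactions and $d\le3$, whereas~\cite{KVS} allows polynomial interactions in any dimension. Our gates act on arbitrary pairs of qubits. The powers of the logarithms are large and have not been optimized.

\bigskip
\noindent\textbf{Organization:}

Section~\ref{sec:prelim} fixes the model and recalls the algorithmic tools. Section~\ref{sec:error} expresses the error of one cut as a commutator. Section~\ref{sec:main} states the main theorem, constructs the circuit and bounds its cost, assuming Theorems~\ref{thm:LR} and~\ref{thm:small}. These are proved in Sections~\ref{sec:LR} and~\ref{sec:small}. Section~\ref{sec:conclusion} discusses what remains open.

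\section{Algorithmic Preliminaries}\label{sec:prelim}

\subsection{The Bose--Hubbard Model and Its Encoding}\label{sec:model}

Let $\Lambda$ be a set of $N\ge2$ bosonic modes. Each mode $x$ has a position $p(x)\in\{0,\dots,N-1\}^3$, and at most $\kappa$ modes share a position. We write $x\sim y$ if $x\ne y$ and $|p(x)-p(y)|_\infty\le1$. In \eqref{eq:H}, $J$ is Hermitian, $U$ is real symmetric, and
\begin{equation}\label{eq:coeff}
|J_{xy}|,\,|U_{xy}|\le1,\qquad J_{xy}=U_{xy}=0\quad\text{unless }x=y\text{ or }x\sim y.
\end{equation}
After grouping sites and rescaling time, this covers the usual lattices in dimensions $d\le3$, with any finite range, several species, disorder and magnetic fluxes. The number $\kappa$ is fixed, and $C$ denotes positive constants that depend only on $\kappa$. For $X\subset\Lambda$, the operator $H_X$ is the sum of the terms of \eqref{eq:H} with $x,y\in X$. The diagonal part of $H$ is
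\[
D(n)=\sum_xJ_{xx}n_x+\sum_{x,y}U_{xy}n_xn_y .
\]

Let $\FF_m$ be the finite-dimensional space of states with at most $m$ bosons, and let $\norm{O}_m$ be the norm of the restriction of $O$ to $\FF_m$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
2|\langle\phi,b_x^\dagger b_y\phi\rangle|\le\langle\phi,(n_x+n_y)\phi\rangle .
\end{equation}
Hence $\norm{H-D}_m\le Cm$ and $\norm{H_X}_m\le Cm^2$.

States of $\FF_\eta$ are encoded by writing each occupation number in binary. Circuits consist of one- and two-qubit gates on arbitrary qubits. A circuit $\mathcal W$ \emph{implements} a unitary $Y$ on a subspace \emph{within $\delta$} if
\[
\norm{\mathcal W(\psi\otimes\ket0)-(Y\psi)\otimes\ket0}\le\delta
\]
for all unit vectors $\psi$ of that subspace. Such errors add under composition, provided that each ideal intermediate state lies in the subspace required by the next step.

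\subsection{Revisit of the Simulation and Sorting Primitives}

We use the truncated Dyson series and robust oblivious amplitude amplification in the following forms.

\begin{lemma}[Low and Wiebe~\cite{LW}]\label{lem:dyson}
Let $G(s)$, $0\le s\le\tau$, be a Hamiltonian with $\norm{G'(s)}\le\alpha'$. Suppose that $G(s)/\alpha$ has a block-encoding, controlled on a register holding $s$, with at most $g$ gates and qubits. Then $\mathcal T\exp(-i\int_0^\tau G(s)\,ds)$ can be implemented within $\delta$ with
\[
(1+\alpha\tau)\,g\,\polylog\big((2+\alpha\tau+\alpha'\tau^2)/\delta\big)
\]
gates. The circuit uses the block-encoding as a black box.
\end{lemma}

\begin{lemma}[Berry, Childs, Cleve, Kothari and Somma~\cite{BCCKS}]\label{lem:oaa}
Let $\Pi$ be a projection, $\mathcal C$ a unitary, and $Y$ a unitary on the range of $\Pi$, with $\norm{\Pi\mathcal C\Pi-\frac12Y\Pi}\le\delta$. Then $-\mathcal C(1-2\Pi)\mathcal C^\dagger(1-2\Pi)\mathcal C$ agrees with $Y$ on the range of $\Pi$ up to an error $\Or(\delta)$.
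\end{lemma}

A Batcher network~\cite{Batcher} sorts $V$ records with $\Or(V\log^2V)$ comparisons in a fixed pattern. It becomes a reversible circuit when the outcomes of the comparisons are kept in ancillas; see~\cite{Beals}. Appendix~\ref{sec:appendix} builds from it all the data movement that we need.

\section{Exact Error Representation for a Cut}\label{sec:error}

This section recalls the decomposition of~\cite{HHKL}, which builds on~\cite{Osborne}, and writes its error as a commutator. Let $z(x)$ be one coordinate of $p(x)$, possibly shifted by an integer or reflected. The level sets of $z$ are called \emph{layers}. For $X\subset\Lambda$ and an integer $w\ge2$, put
\[
X_-=X\cap\{z\le0\},\quad X_+=X\cap\{z\ge1\},\quad S=X\cap\{-w<z\le w\},\quad S_\pm=S\cap X_\pm .
\]
We call $S$ the \emph{slab} of the cut. The evolution of $X$ is approximated by
\begin{equation}\label{eq:cut}
\mathcal U_{\rm cut}(t)=e^{-itH_S}\;e^{it(H_{S_-}+H_{S_+})}\;e^{-it(H_{X_-}+H_{X_+})} .
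\end{equation}
The terms that cross the cut and those that cross the two faces of the slab are
\[
h=H_X-H_{X_-}-H_{X_+}=H_S-H_{S_-}-H_{S_+},\qquad h_-+h_+=H_X-H_S-H_{X\setminus S}.
\]
Here $h$ is supported on the layers $0,1$, while $h_+$ is supported on the layers $w,w+1$ and $h_-$ on the layers $-w,-w+1$.

For $Y\in\{X,S\}$ let $W_Y(t)=e^{-itH_Y}e^{it(H_Y-h)}$ and $h_Y(t)=e^{-itH_Y}he^{itH_Y}$. Then $iW_Y'=h_YW_Y$, and
\[
e^{-itH_X}-\mathcal U_{\rm cut}(t)=\big(W_X(t)-W_S(t)\big)e^{-it(H_X-h)} .
\]
Since $h_S(u)$ commutes with $H_{X\setminus S}$, two applications of Duhamel's formula give
\begin{align*}
W_X(t)-W_S(t)&=-i\int_0^tW_X(t)W_X(s)^\dagger\big(h_X(s)-h_S(s)\big)W_S(s)\,ds,\\
h_X(s)-h_S(s)&=-i\int_0^se^{-i(s-u)H_X}\,[h_-+h_+,h_S(u)]\,e^{i(s-u)H_X}\,du .
\end{align*}
All of these operators preserve $\FF_m$. Taking norms, we obtain the following bound.

\begin{lemma}[Local error of a cut]\label{lem:cut}
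For all $m\ge 0$ and all real $t$,
\[
\norm{e^{-itH_X}-\mathcal U_{\rm cut}(t)}_m\le\frac{t^2}2\sup_{|u|\le|t|}\norm{[h_-+h_+,h_S(u)]}_m .
\]
\end{lemma}

\section{Simulation at the Cost of the Spacetime Volume}\label{sec:main}

The main result is the following.

\begin{thm}\label{thm:main}
Let $\eta,T\ge1$ be integers and $0<\eps<1/2$. Suppose that on each interval $[j-1,j)$, $j=1,\dots,T$, the Hamiltonian $H(t)$ is constant and has the form \eqref{eq:H}, \eqref{eq:coeff}. Then $\mathcal U(T,0)$ can be implemented on $\FF_\eta$ within $\eps$ by an explicit circuit with
\[
NT\,(1+\eta/N)^{2/3}\,\polylog(N\eta T/\eps)
\]
gates on $N\polylog(N\eta T/\eps)$ qubits.
\end{thm}

The error is measured in the operator norm on $\FF_\eta$, so the input may be any superposition of arbitrarily concentrated configurations. States without a sharp bound on the boson number are covered through their tails. For coherent states of bounded density, for example, one takes $\eta=\Or(N+\log(1/\eps))$.

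\subsection{Results on Commutators and Small Blocks}

The proof uses two estimates. The first controls the commutator in Lemma~\ref{lem:cut}.

\begin{thm}\label{thm:LR}
There is a constant $C_*$, depending only on $\kappa$, with the following property. Let $m,w\ge1$ be integers, $\ell\ge\log(4Nm)$ and $|t|\le1$, and assume that
\begin{equation}\label{eq:LRcond}
w\ge C_*\ell,\qquad w^3\ge C_*\ell\,m\,t^2 .
\end{equation}
Let $A=A^\dagger$ be supported on $\{z\le0\}$ and $B$ on $\{z\ge w\}$, and let both conserve the boson number. Then, for every $H$ of the form \eqref{eq:H}, \eqref{eq:coeff},
\[
\norm{[e^{itH}Ae^{-itH},B]}_m\le e^{-w/100}\norm A_m\norm B_m .
\]
\end{thm}

\begin{cor}\label{cor:cut}
There is a constant $C_1\ge2$ with the following property. Let $0<\delta<1/2$, $\ell=\lceil\log(4N\eta/\delta)\rceil$, $m\le\eta$ and $|t|\le1$. If $w\ge C_1\ell$ and $w^3\ge C_1\ell mt^2$, then $\mathcal U_{\rm cut}(t)$ differs from $e^{-itH_X}$ by at most $\delta$ on the states with at most $m$ bosons in $X$.
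\end{cor}

\begin{proof}
Both operators act only on $X$, so it suffices to bound their difference in $\norm{\cdot}_m$, and we may assume $m\ge1$. Apply Theorem~\ref{thm:LR} to the Hamiltonian $H_S$, with $A=h$, $B=h_\pm$ and separation $w-1$. Lemma~\ref{lem:cut} then bounds the error by $Cm^4e^{-(w-1)/100}$, which is at most $\delta$ if $C_1$ is large.
\end{proof}

The second estimate treats the smallest blocks. Since the blocks will be in superposition, their coefficients are read from a quantum register.

\begin{thm}\label{thm:small}
Let $N_0,m\ge1$, $|t|\le1$ and $0<\delta<1/2$. There is a circuit with
\[
(1+m^{2/3}|t|)\,\poly\big(N_0,\log(m/\delta)\big)
\]
gates on $\poly(N_0,\log(m/\delta))$ qubits that does the following. A control register holds a Hermitian matrix $J$ and a real symmetric matrix $U$, both of size $N_0$, whose entries have modulus at most $1$ and $\Or(\log(1/\delta))$ bits. For the corresponding Hamiltonian \eqref{eq:H} on $N_0$ modes, the circuit implements $e^{-itH}$ on $\FF_m$ within $\delta$.
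\end{thm}

\subsection{The Adaptive Circuit}\label{sec:circuit}

Fix a time-independent $H$ whose coefficients have $\Or(\log(1/\delta))$ bits. The accuracy $\delta$ will be chosen in Section~\ref{sec:complexity}, and $\ell$ is as in Corollary~\ref{cor:cut}. From now on $\tO$ hides powers of $\ell$.

\medskip\noindent\textit{Parameters.}
Let $L_0$ be the smallest power of two with $L_0\ge N$, let $Q=1+3\log_2L_0$, and let $\gamma$ be the largest number of the form $2^{-i}$, $i\in\ZZ$, with $\gamma\le Q^{-6}$. The spatial scales are
\[
L_j=2^{-\lfloor j/3\rfloor}L_0,\qquad w_j=\gamma L_j/4 .
\]
A \emph{block of level $j$} is a set of modes whose positions lie in a box with $L_j/2$ points along each of the first $(j\bmod3)$ directions and $L_j$ points along the others. It has at most $\kappa L_j^3$ modes. Let $j_*$ be the first level with $w_{j_*}<C_1\ell$. Then $j_*<Q$, the widths $w_j$ with $j<j_*$ are integers, and a block of level $j_*$ has at most $N_0:=\kappa L_{j_*}^3=\tO(1)$ modes. The time scales are defined by
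\begin{equation}\label{eq:param}
K=(2Q)^3,\qquad \Theta=64\,C_1\ell\,\gamma^{-3},\qquad t_0^{-1}=\Big\lceil K\sqrt{\kappa\Theta\eta/N}\,\Big\rceil,\qquad t_k=K^{-k}t_0 .
\end{equation}

\medskip\noindent\textit{Tables.}
A \emph{table of size $V$} is a register of $V$ slots. Each slot is blank or holds the record of one mode $x$. A record consists of the occupation $n_x$ and of \emph{static data}: the name $x$, the position $p(x)$, the nonzero entries in row $x$ of $J$ and $U$, and a label. It has $\tO(1)$ bits. A basis state of the table is \emph{valid at level $j$} if its modes are distinct, the modes with any one label form a block of level $j$, and the total occupation is at most $\eta$. We write $m(X)$ for the number of bosons in a block $X$.

We construct circuits $\Sim_\pm(j,k,V)$ that act on tables of size $V$. The \emph{ideal action} of $\Sim_\pm(j,k,V)$, on the span of the states valid at level $j$, keeps the static data and applies
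\begin{equation}\label{eq:ideal}
\prod_{\text{blocks }X}e^{\mp it_kH_X}
\end{equation}
to the occupations. Sizes are rounded down, and calls of size zero are omitted.

\medskip\noindent\textit{The recursive step, $j<j_*$.}
\begin{enumerate}
\item Compute $m(X)$ for every block. Call $X$ \emph{dense} if $\Theta\,m(X)\,t_k^2>L_j^3$, and \emph{sparse} otherwise. There are at most $\Theta\eta t_k^2/L_j^3$ dense blocks. By \eqref{eq:param}, the number of modes in them is at most
\begin{equation}\label{eq:dense}
\kappa L_j^3\cdot\frac{\Theta\eta t_k^2}{L_j^3}\le NK^{-2(k+1)} .
\end{equation}

\item Move the dense blocks to a table of size $V'=\min(V,NK^{-2(k+1)})$. Apply $\Sim_\pm(j,k+1,V')$ to it $K$ times, and move the records back.

\item Let $z$ be coordinate number $1+(j\bmod3)$. For $\theta\in\{0,\dots,\gamma^{-1}-1\}$, consider the cuts between the layers $z_0$ and $z_0+1$, with slabs $\{z_0-w_j<z\le z_0+w_j\}$, where
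\[
z_0\in2w_j\theta+\tfrac12L_j\ZZ .
\]
As $\theta$ varies, these $\gamma^{-1}$ families of slabs partition the layers. Compute the first $\theta$ whose slabs contain at most $\gamma V$ of the modes in sparse blocks.

\item Apply to all sparse blocks the three factors of \eqref{eq:cut} for these cuts, in the following order:
\begin{itemize}
\item $\Sim_\pm(j+1,k,V)$ on the pieces of the sparse blocks between consecutive cuts;
\item $\Sim_\mp(j+1,k,\gamma V)$ on their half slabs;
\item $\Sim_\pm(j+1,k,\gamma V)$ on their slabs.
\end{itemize}
For each call, move the relevant records to a table of the stated size, append to each label the index of its piece, half slab or slab, and undo this afterwards. The new blocks extend over at most $L_j/2$ layers, so they have level $j+1$.

\item Erase $\theta$, the marks ``dense'' and ``sparse'', and the numbers $m(X)$, by reversing the circuits that computed them.
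\end{enumerate}
When started from $(0,0,N)$, every call has $V\le NK^{-2k}$, so the recursion is finite.

\medskip\noindent\textit{The last level, $j=j_*$.}
Compute $m(X)$ for every block. Empty blocks need no action. For each power of two $m$ with $1\le m<2\eta$, at most $\min(V,2\eta/m)$ blocks satisfy $m/2<m(X)\le m$. Provide that many groups of $N_0$ slots, and move these blocks into them, one block per group. Apply the circuit of Theorem~\ref{thm:small}, with parameters $m$ and $\pm t_k$, to every group; blank slots count as empty modes with zero coefficients. Move the records back, and finally erase the numbers $m(X)$.

\begin{lemma}\label{lem:call}
Apart from its recursive calls, $\Sim_\pm(j,k,V)$ uses $\tO(V)$ qubits and
\begin{equation}\label{eq:own}
\tO\big(V+t_kV^{1/3}\eta^{2/3}\big)
\end{equation}
gates. If the recursive calls are replaced by their ideal actions, it implements \eqref{eq:ideal} within $CN\ell\delta$.
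\end{lemma}

\begin{proof}
By Appendix~\ref{sec:appendix}, the sums, counts and moves cost $\tO(V)$ gates and qubits. At the last level, the groups for one value of $m$ cost $\tO(1)$ times
\[
\min(V,2\eta/m)\,(1+m^{2/3}t_k)\le V+t_kV^{1/3}(2\eta)^{2/3}.
\]
There are $\Or(\ell)$ values of $m$, which proves \eqref{eq:own}.

For the error, split the valid subspace into orthogonal sectors by fixing all static data and all numbers $m(X)$. Every ancilla that is kept during a recursive call is a function of the sector; this includes the outcomes of the comparisons in the sorting networks. Each recursive call receives a valid table. Its ideal action moves bosons only within the blocks $X$, and so preserves the sector. All ancillas are therefore erased exactly, and it suffices to bound the error in each sector.

Let $j<j_*$. A dense block is evolved exactly, because $Kt_{k+1}=t_k$. A sparse block satisfies
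\[
C_1\ell\,m(X)\,t_k^2\le\gamma^3L_j^3/64=w_j^3,\qquad w_j\ge C_1\ell .
\]
At most two cuts have modes of $X$ on both sides. For any other cut, the two slab factors in \eqref{eq:cut} cancel. Apply Corollary~\ref{cor:cut} to $X$ and the first of these cuts, and then to the piece that contains the second. The slabs are disjoint, so the resulting factors can be ordered as in Step~4. The error is at most $2\delta$ per block. At the last level, the error is at most $\delta$ for each of the $\Or(V\ell)$ groups.
\end{proof}

\subsection{Quantum Algorithm Complexity}\label{sec:complexity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round the real and imaginary parts of the coefficients toward zero, to precision $\delta$. This changes $\mathcal U(T,0)$ by at most $C\eta^2T\delta$ on $\FF_\eta$. For each unit time interval, write the static data next to the occupations, with one common label. Apply $\Sim_+(0,0,N)$ a total of $1/t_0$ times, and clear the static data.

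Consider the tree of all calls made by one $\Sim_+(0,0,N)$. A call with indices $(j,k)$ is reached by $k$ descents through Step~2 and $j$ descents through Step~4. Suppose that $s$ of the latter go to half slabs or slabs. The number of such calls is at most
\[
\binom{j+k}{k}K^k\binom js2^s\le Q^kK^k\binom js2^s,
\]
since $\binom{j+k}k\le(j+1)^k$. Each of them has size
\[
V\le N\min(\gamma^s,K^{-2k})\le N\gamma^{s/2}K^{-k}.
\]
Using $\gamma^{1/6}\le1/Q$ and $K^{1/3}=2Q$, we obtain
\begin{equation}\label{eq:sum}
\sum_{\rm calls}V^{1/3}K^{-k}\le N^{1/3}\sum_{j<Q}(1+2\gamma^{1/6})^j\sum_{k\ge0}(QK^{-1/3})^k\le2e^2Q\,N^{1/3}.
\end{equation}
The bound $V\le NK^{-2k}$ also gives
\begin{equation}\label{eq:V}
V\le N^{2/3}\,V^{1/3}K^{-k}.
\end{equation}
So \eqref{eq:own} is at most $\tO(N^{2/3}+t_0\eta^{2/3})\,V^{1/3}K^{-k}$, and by \eqref{eq:sum} the whole tree costs $\tO(N+t_0N^{1/3}\eta^{2/3})$ gates. There are $T/t_0$ trees, and $1/t_0=\tO(1+\sqrt{\eta/N})$. The total number of gates is
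\[
\tO\Big(T\big(N+N^{1/2}\eta^{1/2}+N^{1/3}\eta^{2/3}\big)\Big)=\tO\big(NT(1+\eta/N)^{2/3}\big).
\]
The recursion has depth $\Or(\log N)$ and ancillas are reused, so $\tO(N)$ qubits suffice.

Every call has $V\ge1$, so by \eqref{eq:sum} and \eqref{eq:V} a tree contains at most $2e^2QN$ calls. Replace the calls by their ideal actions, starting from the leaves. By Lemma~\ref{lem:call}, the total error is at most
\[
C\eta^2T\delta+C\,(T/t_0)\,QN^2\ell\,\delta\le(2N\eta T)^C\,\delta\log^2(1/\delta).
\]
This is at most $\eps$ for $\delta=(\eps/(2N\eta T))^{C'}$ with a large constant $C'$. Then $\ell=\Or(\log(N\eta T/\eps))$, and the theorem follows.
\end{proof}

At constant filling, the dependence on $N$ and $T$ is optimal up to logarithms. The following is a direct consequence of the lower bound in~\cite{HHKL}, and the reduction is given in Appendix~\ref{sec:appendix}.

\begin{prop}\label{prop:lower}
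For all $n$ and $T_0\le4^n$ there is an instance of Theorem~\ref{thm:main} on a chain, with on-site interactions, $N=\Or(n)$, $\eta=N/2$ and $T\le T_0\polylog(nT_0)$, whose simulation to a small constant error requires $NT/\polylog(NT)$ gates.
\end{prop}

\section{Commutator Estimates and Proof of Theorem~\ref{thm:LR}}\label{sec:LR}

\subsection{The Role of the Cancellation and Proof Intuition}

This subsection is motivation only. Suppose that the occupations are at most $M$. In the interaction picture with respect to $D$, a hopping term becomes $e^{it\Omega}b_x^\dagger b_y$, where $\Omega$ is affine in the occupations. Each hop changes $\Omega$ by $\Or(1)$. The commutator of two such terms at times $t$ and $s$ therefore has size
\[
\Or\big(M+M^2(|t|+|s|)\big),
\]
whereas the product of their norms is $M^2$. This is the bosonic counterpart of the factor of $\Delta t$ per commutator in~\cite{AFL,FLS,BFZ}, with $D$ in the role of the Laplacian. It suggests the time scale $M^{-1/2}$ in place of $M^{-1}$. If $m$ bosons occupy $w$ layers, then half of the layers hold $M\lesssim m/w$ bosons each. Crossing those layers should take time $wM^{-1/2}\gtrsim(w^3/m)^{1/2}$, in agreement with \eqref{eq:LRcond}.

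We capture the cancellation by a closed system of inequalities for the commutators of the evolved observable with $b_x$ and with $n_x$. The method of following commutators with the generators comes from the study of oscillator lattices~\cite{NRSS}. Lieb--Robinson bounds that exploit small commutators appear in~\cite{PHKM} and in an appendix of~\cite{HHKL}, and Wang and Hazzard~\cite{WH} obtained a velocity of the order of the square root of the total boson number.

Two further points need care. We do not know which layers are lightly occupied, and the crowded layers can amplify a signal. We therefore group the layers into intervals of logarithmic length. A crowded stretch costs only a polynomial factor, which one light interval absorbs. The number of patterns of light intervals is small enough for a union bound.

\subsection{Weighted Boson Numbers and Capped Modes}

The first lemma says that light regions stay light for unit time. Propagation bounds of this kind are known~\cite{SHOE,FLSigal,KVS,EL}, and we include a proof of the form that we use.

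\begin{lemma}\label{lem:moment}
Let $\rho:\Lambda\to(0,1]$ satisfy $\rho(x)\le2\rho(y)$ whenever $x\sim y$, and let $\mathcal N=\sum_x\rho(x)n_x$. Put $\sigma=e^{-54\kappa}$. For $0<\lambda\le1$, $|t|\le1$ and $\psi\in\FF_m$,
\[
\norm{e^{\sigma\lambda\mathcal N}e^{-itH}\psi}\le\norm{e^{\lambda\mathcal N}\psi}.
\]
\end{lemma}

\begin{proof}
Replacing $H$ by $-H$ if necessary, assume $t\ge0$. Let $\lambda_s=\lambda e^{-54\kappa s}$ and $\phi=\phi(s)=e^{\lambda_s\mathcal N}e^{-isH}\psi$. Since $\langle\phi,H\phi\rangle$ is real,
\[
\frac12\frac{d}{ds}\norm\phi^2=\lambda_s'\langle\phi,\mathcal N\phi\rangle+\operatorname{Im}\sum_{x\sim y}J_{xy}\big(e^{\lambda_s(\rho(x)-\rho(y))}-1\big)\langle\phi,b_x^\dagger b_y\phi\rangle ,
\]
where the sum is over ordered pairs. The factor in parentheses has modulus at most $2\lambda_s\min(\rho(x),\rho(y))$, and each mode has at most $27\kappa$ neighbors. By \eqref{eq:CS}, the sum has modulus at most $54\kappa\lambda_s\langle\phi,\mathcal N\phi\rangle$. Hence $\norm{\phi(s)}$ is nonincreasing. Finally, $\lambda_t\ge\sigma\lambda$ and $\mathcal N\ge0$.
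\end{proof}

Next we modify the Hamiltonian on a set of modes, which we call \emph{capped}. Fix an integer $M\ge1$. For a capped mode let $a_x\ket n=\sqrt{\min(n,M)}\,\ket{n-1}$, and for the other modes let $a_x=b_x$. For a capped mode,
\[
\norm{a_x}\le\sqrt M,\qquad F_x:=[a_x,a_x^\dagger]=\mathbf 1[n_x<M].
\]
Define
\[
\tilde H=D+\sum_{x\sim y}J_{xy}\,a_x^\dagger a_y .
\]
Inequality \eqref{eq:CS} also holds for the $a_x$, so $\|H-\tilde H\|_m\le Cm$. Moreover, $H-\tilde H$ annihilates every occupation basis state in which all capped modes have $n_x<M$.

Let $A$ be as in Theorem~\ref{thm:LR}, with $\norm A_m\le1$. For $0\le s\le1$ put $\tilde A(s)=e^{is\tilde H}Ae^{-is\tilde H}$ and
\[
\beta_x(s)=\|[\tilde A(s),a_x]\|_m,\qquad \nu_x(s)=\|[\tilde A(s),n_x]\|_m,\qquad u_\zeta(s)=\max_{z(x)=\zeta}\max\big(\beta_x(s),\nu_x(s)\big),
\]
with $u_\zeta=0$ if the layer $\zeta$ has no modes.

\begin{lemma}\label{lem:ineq}
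Let $\zeta\ge1$ and $0\le t\le1$.
\begin{enumerate}
\item[(a)] If all modes in the layers $\zeta-1,\zeta,\zeta+1$ are capped, then
\[
u_\zeta(t)\le C_0\sqrt M\int_0^t\max(u_{\zeta-1},u_\zeta,u_{\zeta+1})(s)\,ds,
\]
where $C_0$ depends only on $\kappa$.
\item[(b)] If $O$ is supported on $\{z>\zeta\}$ and maps $\FF_m$ into itself, then
\[
\|[\tilde A(t),O]\|_m\le CNm\norm O_m\int_0^t\max(u_\zeta,u_{\zeta+1})(s)\,ds .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with two bounds at a fixed time. The operator $\tilde A$ is self-adjoint and conserves the boson number. So $[\tilde A,a_x^\dagger]:\FF_{m-1}\to\FF_m$ is minus the adjoint of $[\tilde A,a_x]:\FF_m\to\FF_{m-1}$, and it has norm $\beta_x$. The Leibniz rule gives
\begin{equation}\label{eq:hopcomm}
\|[\tilde A,a_x^\dagger a_y]\|_m\le\beta_x\norm{a_y}_m+\norm{a_x}_m\beta_y .
\end{equation}
Next, $\|e^{i\vartheta n_x}\tilde Ae^{-i\vartheta n_x}-\tilde A\|_m\le|\vartheta|\nu_x$. The average of $e^{i\vartheta n_x}\tilde Ae^{-i\vartheta n_x}$ over $\vartheta\in[-\pi,\pi]$ commutes with $n_x$, because $n_x$ has integer spectrum, and it lies within $\frac\pi2\nu_x$ of $\tilde A$. Hence
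\begin{equation}\label{eq:Fcomm}
\|[\tilde A,F_x]\|_m\le\pi\nu_x .
\end{equation}

(a) For a fixed operator $O$, the Jacobi identity shows that $f(s)=[\tilde A(s),O]$ satisfies
\begin{equation}\label{eq:jacobi}
f'=i[\tilde H,f]-i\big[\tilde A,[\tilde H,O]\big].
\end{equation}
Let $z(x)=\zeta$, so that $f(0)=0$ for $O=n_x$ and for $O=a_x$. We have
\[
[\tilde H,n_x]=\sum_{y:\,y\sim x}\big(J_{yx}a_y^\dagger a_x-J_{xy}a_x^\dagger a_y\big).
\]
The first term of \eqref{eq:jacobi} generates an isometric flow, so \eqref{eq:hopcomm} yields
\[
\nu_x(t)\le2\sqrt M\int_0^t\sum_{y:\,y\sim x}(\beta_x+\beta_y)\,ds .
\]
For $O=a_x$ we have
\[
[\tilde H,a_x]=-\Omega_xa_x-\sum_{y:\,y\sim x}J_{xy}F_xa_y,\qquad \Omega_x=J_{xx}+U_{xx}+2\sum_yU_{xy}n_y .
\]
Equation \eqref{eq:jacobi} becomes
\[
f'=i(\tilde H+\Omega_x)f-if\tilde H+i[\tilde A,\Omega_x]a_x+i\sum_{y:\,y\sim x}J_{xy}\Big([\tilde A,F_x]a_y+F_x[\tilde A,a_y]\Big).
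\]
The operator $\Omega_x$ is large, but it is self-adjoint and preserves $\FF_m$. The first two terms therefore generate multiplication by unitaries of $\FF_m$ on the left and on the right, and this does not change $\norm f_m$. By \eqref{eq:Fcomm},
\[
\beta_x(t)\le\int_0^t\Big(2\sqrt M\sum_y|U_{xy}|\nu_y+\sum_{y:\,y\sim x}\big(\pi\sqrt M\,\nu_x+\beta_y\big)\Big)ds .
\]
The two integral inequalities prove (a).

(b) Write $\tilde H=\tilde H_\le+\tilde H_>+\tilde h$, where the first two operators are supported on $\{z\le\zeta\}$ and $\{z>\zeta\}$, and $\tilde h$ collects the terms that join the layers $\zeta$ and $\zeta+1$. Let $O_s=e^{i(s-t)\tilde H_>}Oe^{-i(s-t)\tilde H_>}$ and $f(s)=[\tilde A(s),O_s]$. Since $O_s$ is supported on $\{z>\zeta\}$, we have $f(0)=0$ and $O_s'=i[\tilde H-\tilde h,O_s]$. Thus
\[
f'=i[\tilde H-\tilde h,f]+i\big[[\tilde h,\tilde A],O_s\big],\qquad\text{so}\qquad\norm{f(t)}_m\le2\norm O_m\int_0^t\|[\tilde h,\tilde A(s)]\|_m\,ds .
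\]
The operator $\tilde h$ has at most $CN$ terms. Their commutators with $\tilde A$ are bounded by \eqref{eq:hopcomm} with $\norm{a_x}_m\le\sqrt m$, and by $\|[\tilde A,n_xn_y]\|_m\le m(\nu_x+\nu_y)$. This proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:LR}}

\begin{proof}
We may assume that $0\le t\le1$ and $\norm A_m=\norm B_m=1$. Let $r=\lceil C_2\ell\rceil$. The constant $C_2\ge100$ is fixed in Step~3, and $C_*$ is chosen after it.

\medskip\noindent\textit{Step 1: light intervals.}
Choose $q=\lfloor(w-1)/(2r)\rfloor$ disjoint intervals $I_1,\dots,I_q$ of $2r$ consecutive integers in $\{1,\dots,w-1\}$. For large $C_*$ we have $w\ge8r$, and then $w/(4r)\le q\le w/(2r)$. Let $\bar z(x)$ be the point of $[0,w]$ closest to $z(x)$, and define
\[
\rho_i(x)=2^{-\dist(\bar z(x),I_i)},\qquad \mathcal N_i=\sum_x\rho_i(x)n_x .
\]
Each $\rho_i$ satisfies the hypothesis of Lemma~\ref{lem:moment}. It is constant on $\{z\le0\}$ and on $\{z\ge w\}$, so $A$ and $B$ commute with every $\mathcal N_i$. Also $\sum_i\rho_i\le3$, so $\sum_i\mathcal N_i\le3m$ on $\FF_m$.

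Put $M_0=w+6m/q$. For $G\subset\{1,\dots,q\}$, let $P_G$ project onto the basis states of $\FF_m$ for which $\{i:\mathcal N_i\le M_0\}=G$. These projections sum to the identity and commute with $B$. By Markov's inequality, $P_G=0$ unless $|G|\ge q/2$.

\medskip\noindent\textit{Step 2: capping.}
Fix $G$ with $|G|\ge q/2$. Cap the modes with $z(x)\in\bigcup_{i\in G}I_i$ at $M=\lceil2M_0/\sigma^2\rceil$. Let $\psi$ be a unit vector in the range of $P_G$, and let $\phi$ be one of the vectors
\begin{equation}\label{eq:phis}
e^{-isH}\psi,\qquad e^{isH}Ae^{-itH}\psi\qquad(0\le s\le t).
\end{equation}
For $i\in G$, at most two applications of Lemma~\ref{lem:moment} give $\|e^{\sigma^2\mathcal N_i}\phi\|\le e^{M_0}$. Hence $\norm{\mathbf 1[\mathcal N_i\ge M]\phi}\le e^{-M_0}\le e^{-w}$. Since $n_x\le\mathcal N_i$ when $z(x)\in I_i$, it follows that
\[
\|(H-\tilde H)\phi\|\le Cmq\,e^{-w}.
\]
Write $A(t)=e^{itH}Ae^{-itH}$ and
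\[
A(t)-\tilde A(t)=(e^{itH}-e^{it\tilde H})Ae^{-itH}+e^{it\tilde H}A(e^{-itH}-e^{-it\tilde H}).
\]
Apply this to $\psi$, and expand each difference by Duhamel's formula so that $H-\tilde H$ acts on the vectors \eqref{eq:phis}. This gives $\|(A(t)-\tilde A(t))P_G\|_m\le Cmqe^{-w}$. As $B$ commutes with $P_G$,
\begin{equation}\label{eq:step2}
\norm{[A(t),B]P_G}_m\le\|[\tilde A(t),B]\|_m+Cmq\,e^{-w}.
\end{equation}

\medskip\noindent\textit{Step 3: decay across each light interval.}
Let $v=eC_0\sqrt M$. For a function $f$ on $[0,1]$ write $\langle f\rangle=\sup_{0\le s\le1}e^{-vs}f(s)$. Put
\[
g_\zeta=\langle u_\zeta\rangle,\qquad \Gamma_\zeta=\max\Big(\sup_{\zeta'\ge\zeta}g_{\zeta'},\ \big\langle\|[\tilde A(\cdot),B]\|_m\big\rangle\Big).
\]
The sequence $\Gamma_\zeta$ is nonincreasing, and $\Gamma_1\le2m$.

Let $i\in G$ and $I_i=\{z_0+1,\dots,z_0+2r\}$. By Lemma~\ref{lem:ineq}(a),
\[
g_\zeta\le e^{-1}\max(g_{\zeta-1},g_\zeta,g_{\zeta+1})\qquad\text{for }z_0+2\le\zeta\le z_0+2r-1 .
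\]
Iterating $r-1$ times from the two middle layers gives
\[
\max(g_{z_0+r},g_{z_0+r+1})\le e^{1-r}\,\Gamma_{z_0+1}.
\]
Now apply Lemma~\ref{lem:ineq}(b) with $\zeta=z_0+r$ to $O=B$, and to $O=a_x$ and $O=n_x$ for all $x$ with $z(x)>\zeta$. All of these have $\norm O_m\le m$. We obtain
\[
\Gamma_{z_0+r+1}\le CNm^2e^{1-r}\,\Gamma_{z_0+1}\le e^{-r/2}\,\Gamma_{z_0+1}.
\]
The last inequality holds once $C_2$ is large, since $\ell\ge\log(4Nm)$. Using it for the intervals in $G$ from left to right, and noting that $r|G|/2\ge rq/4\ge w/16$, we find
\[
\|[\tilde A(t),B]\|_m\le2m\,e^{vt-w/16}.
\]

\medskip\noindent\textit{Step 4: summation.}
We have $M\le C(w+\ell m/w)$. By \eqref{eq:LRcond}, for large $C_*$,
\[
vt\le C\Big(\sqrt w+\sqrt{\ell mt^2/w}\Big)\le w/32 .
\]
There are at most $2^q\le e^{w/200}$ sets $G$. Summing \eqref{eq:step2} over them gives
\[
\norm{[A(t),B]}_m\le e^{w/200}\big(2m\,e^{-w/32}+Cmw\,e^{-w}\big)\le e^{-w/100},
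\]
again for large $C_*$.
\end{proof}

\section{Frozen Coefficients and Proof of Theorem~\ref{thm:small}}\label{sec:small}

In a time $m^{-2/3}$ the occupations change by about $m^{1/3}$. If they are known to that precision, we can freeze the hopping amplitudes and linearize $D$. The result is a tight-binding model in a uniform field on the lattice of occupations, which is exactly solvable; compare~\cite{DK}. The remainder has size about $m^{2/3}$, and we treat it in the interaction picture. The record of the approximate occupations is not conserved. It can nevertheless be erased by amplitude amplification, because the block has few modes.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume $t>0$, by changing the sign of $H$ if necessary. Divide the time into $\lceil m^{2/3}t\rceil\le m$ equal steps of length $\tau\le m^{-2/3}$, and let $\delta'=\delta/(Cm)$. It suffices to implement $e^{-i\tau H}$ within $\Or(\delta')$ with $\poly$ gates, where $\poly$ stands for $\poly(N_0,\log(m/\delta))$. All arithmetic below is carried out with $\poly$ bits, enough to make its total error $\Or(\delta')$.

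\medskip\noindent\textit{Step 1: the propagator is almost banded.}
Let $\varphi(u)=\sqrt{\min(\max(u,0),m)}$. Let $e_x$ be the unit vectors of $\ZZ^{N_0}$, and let $\mathsf S_{xy}\ket n=\ket{n+e_x-e_y}$. On $\ell^2(\ZZ^{N_0})$ consider
\[
D(n)+\sum_{x\ne y}J_{xy}\,\mathsf S_{xy}f_{xy}(n),\qquad f_{xy}(n)=\varphi(n_x+1)\varphi(n_y).
\]
This operator is self-adjoint, leaves $\FF_m$ invariant, and agrees there with $H$. We denote it by $H$ as well. Its off-diagonal part has norm at most $N_0^2m$. In the Dyson series of $e^{-i\tau H}$ with respect to that part, the term of order $k$ has norm at most $(N_0^2m^{1/3})^k/k!$ and changes each $n_x$ by at most $k$. Put
\[
R=\big\lceil e^2N_0^2m^{1/3}+\log(2/\delta')\big\rceil,\qquad R_1=N_0R,\qquad R_2=R_1+R .
\]
The terms of order greater than $R$ have total norm at most $\delta'$. Note that $R_2\le m^{1/3}\poly$.

\medskip\noindent\textit{Step 2: evolution near a given point.}
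Suppose that a control register holds $c\in[-R_1,m+R_1]^{N_0}\cap\ZZ^{N_0}$, and that the input is supported on $|n-c|_\infty\le R_1$. With $\xi=n-c$,
\[
D(n)=D(c)+\omega\cdot\xi+\xi\cdot U\xi,\qquad\omega_x=J_{xx}+2(Uc)_x .
\]
Therefore $e^{-i\tau H}=e^{-i\tau(D(c)+\omega\cdot\xi)}\,\mathcal T\exp(-i\int_0^\tau H^c(s)\,ds)$, where
\[
H^c(s)=\xi\cdot U\xi+\sum_{x\ne y}J_{xy}e^{is(\omega_x-\omega_y)}\,\mathsf S_{xy}f_{xy}(n).
\]
The first factor is a computable phase. For the second, store each $n_x$ as a signed integer modulo $P$, the smallest power of two larger than $4(m+R_2+1)$, and let the shifts be cyclic. Let $\Pi_c$ project onto the window $|n-c|_\infty\le R_2$, which does not wrap around. Define
\[
H_0(s)=\sum_{x\ne y}J_{xy}e^{is(\omega_x-\omega_y)}\varphi(c_x)\varphi(c_y)\,\mathsf S_{xy},\qquad H_1(s)=\Pi_c\big(H^c(s)-H_0(s)\big)\Pi_c .
\]
Both are Hermitian. The sum $H_0+H_1$ has the same matrix elements as $H^c$ within the window, and its off-diagonal part also has norm at most $N_0^2m$. A path of at most $R$ hops from the support of the input stays in the window. The two Dyson series in the off-diagonal parts thus agree on the input up to order $R$, and the two propagators agree on it within $2\delta'$.

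The operators $H_0(s)$ are all diagonal in the Fourier basis of $(\ZZ/P\ZZ)^{N_0}$. The eigenvalues of $\int_0^sH_0$ are sums of at most $N_0^2$ elementary expressions. So $W_0(s)=\exp(-i\int_0^sH_0)$ can be implemented with $\poly$ gates, controlled on $s,c,J,U$, by Fourier transforms and arithmetic.

Since $|\varphi(u)-\varphi(u')|\le|u-u'|^{1/2}$ and $\varphi\le\sqrt m$, in the window we have
\[
|f_{xy}(n)-\varphi(c_x)\varphi(c_y)|\le2\sqrt{m(R_2+1)},\qquad|\xi\cdot U\xi|\le N_0^2R_2^2 .
\]
The operator $H_1(s)$ is a diagonal matrix plus at most $N_0^2$ products of a shift and a diagonal matrix, all with computable entries. Block-encode each diagonal matrix by a controlled rotation, and take the linear combination. This block-encodes $H_1(s)/\alpha$ with $\poly$ gates, where
\[
\alpha=N_0^2\Big(R_2^2+2\sqrt{m(R_2+1)}\Big)\le m^{2/3}\poly .
\]
Apply Lemma~\ref{lem:dyson} to $G(s)=W_0(s)^\dagger H_1(s)W_0(s)$, and then apply $W_0(\tau)$. We have $\alpha\tau\le\poly$, and $\norm{G'}$ is bounded by a polynomial in $m,N_0,R_2$, uniformly in $c,J,U$. We obtain one circuit $\mathcal W$ of $\poly$ gates which, for every such $c$, implements $e^{-i\tau H}$ within $\Or(\delta')$ on the inputs supported on $|n-c|_\infty\le R_1$.

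\medskip\noindent\textit{Step 3: creating and erasing the point $c$.}
For $i=1,2$ define the isometry
\[
E_i\ket n=\ket n\otimes(2R_i+1)^{-N_0/2}\sum_{|c-n|_\infty\le R_i}\ket c .
\]
It is realized by a circuit $\mathcal P_i$ of $\poly$ gates, which prepares a uniform superposition and adds $n$ to it. If $|n-n'|_\infty\le R$, then the cube of radius $R_1$ around $n$ lies in the cube of radius $R_2$ around $n'$. For every operator $Y$ that changes each $n_x$ by at most $R$, it follows that
\[
E_2^\dagger(Y\otimes I)E_1=\chi Y,\qquad\chi=\Big(\frac{2R_1+1}{2R_2+1}\Big)^{N_0/2}\ge\Big(1+\frac1{N_0}\Big)^{-N_0/2}>\frac12 .
\]
By Step~1, $\|E_2^\dagger(e^{-i\tau H}\otimes I)E_1-\chi e^{-i\tau H}\|\le2\delta'$. On $E_1\FF_m$, each component with a fixed value of $c$ satisfies the assumption of Step~2, so $\mathcal W$ implements $e^{-i\tau H}\otimes I$ there within $\Or(\delta')$.

Let $\Pi$ project onto $\FF_m$ with all ancillas zero, including the register for $c$. The reflection $1-2\Pi$ costs $\poly$ gates, and we have shown that
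\[
\Pi\,\mathcal P_2^\dagger\mathcal W\mathcal P_1\,\Pi=\chi\,e^{-i\tau H}\Pi+\Or(\delta').
\]
A rotation of one more ancilla lowers the known factor $\chi$ to $1/2$. Lemma~\ref{lem:oaa} then completes the proof.
\end{proof}

\section{Conclusion and Discussion}\label{sec:conclusion}

We have shown that the Bose--Hubbard model in up to three dimensions can be simulated, for every state of bounded average filling, with a number of gates nearly linear in the spacetime volume and polylogarithmic in the accuracy. For this model, with piecewise constant coefficients, this determines up to logarithms the optimal gate complexity asked for in~\cite{KVS}. It also shows that the cancellation behind superconvergence has a bosonic form with algorithmic consequences, in the direction proposed in~\cite{BFZ}.

Several questions remain. The restriction $d\le3$ is used in an essential way in \eqref{eq:dense}, where the volume of a block is compared with the number of bosons needed to send a signal across it. We do not know the optimal cost for $d\ge4$, for interactions of higher degree, or for circuits with only nearest-neighbor gates. We do not claim that the exponent $2/3$ of the filling is optimal. It comes from Theorem~\ref{thm:small} alone, and the rest of the algorithm has exponent $1/2$. Finally, lattice $\phi^4$ theory (see~\cite{LS}) has no conserved particle number. The energy of a block is a natural substitute, but it is not diagonal in the computational basis, so the erasure step would need a new argument.

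\appendix
\section{Auxiliary Proofs}\label{sec:appendix}

\begin{proof}[Operations on tables]
We check that the operations of Section~\ref{sec:circuit} cost $\tO(V)$ gates, and that the ancillas kept during a call depend only on the static data and the numbers $m(X)$.

\emph{Sums.} Sort the slots by label. A forward scan computes running sums of the occupations within each label, and a backward scan distributes the total. Copy $m(X)$ into a new field of each slot and undo both scans at once. Then undo the sort, carrying the new field along. This clears the outcomes of the comparisons, since they depend only on the labels. The net effect is to add $m(X)$ to the new field, with no other trace of the occupations. The inverse circuit clears the field whenever the numbers $m(X)$ are unchanged.

\emph{Counts and labels.} For each of the $\gamma^{-1}=\tO(1)$ values of $\theta$, one scan counts the modes of sparse blocks that lie in the slabs. New labels are computed slot by slot from the static data and $\theta$. A label grows by $\Or(\log N)$ bits per level.

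\emph{Moves.} Suppose that at most $V'\le V$ records are marked, with the marks stored in a separate field. Sort by the mark, so that the marked records lie among the first $V'$ slots. Controlled on its mark, swap each of these slots with the corresponding slot of a blank table of size $V'$. The inverse circuit moves the records back. No comparison involves an individual occupation.

\emph{Groups at the last level.} To each selected record attach $N_0$ blank slots that carry its label. Sort by label, with blank slots last within each label, and mark the first $N_0$ slots of each selected label by a scan. Sorting by mark and then by label puts the selected blocks into consecutive groups of $N_0$ slots, which are moved as above. Within a group, the matrices $J$ and $U$ are assembled from the static data by comparing names, at cost $\tO(1)$, and are erased after use.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
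By~\cite[Theorem~2]{HHKL}, for $T_0\le4^n$ there is a bounded, piecewise constant, nearest-neighbor Hamiltonian on a chain of $n$ qubits whose evolution for time $T_0$ requires $\widetilde\Omega(nT_0)$ two-qubit gates at constant error. This holds with arbitrary connectivity and any number of ancillas. By~\cite[Theorem~1]{HHKL}, the same evolution is approximated to any constant error by a nearest-neighbor circuit of depth $T_0\polylog(nT_0)$ on $\Or(n)$ qubits.

Encode each of these qubits by one boson in two adjacent modes of a chain. Any one-qubit gate is generated by $J$ in $\Or(1)$ unit time intervals. For two neighboring qubits, apply a balanced beam splitter to their two adjacent modes, then the phase $e^{-i\pi n_x(n_x-1)/2}$ to both of these modes, and then the inverse beam splitter. The beam splitter maps $\ket{1,1}$ to a combination of $\ket{2,0}$ and $\ket{0,2}$. So this sequence multiplies $\ket{1,1}$ by $-1$ and fixes $\ket{0,0}$, $\ket{0,1}$ and $\ket{1,0}$. It is a controlled-$Z$ gate up to bit flips, and it takes $\Or(1)$ unit intervals. Every layer of the circuit is therefore a Bose--Hubbard evolution of duration $\Or(1)$.

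Suppose that this evolution can be simulated with $g$ gates. Encoding and decoding cost $\Or(1)$ gates per qubit, and are needed only for the at most $2g$ qubits whose modes these gates touch. The hard qubit evolution can then be simulated with $\Or(g)$ gates. Hence $g=\widetilde\Omega(nT_0)=\widetilde\Omega(NT)$.
\end{proof}

\end{document}
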